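\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcounter{egapar}[section]
\renewcommand{\theegapar}{\thesection.\arabic{egapar}}
\newcommand{\egapar}{\par\vspace{0.5\baselineskip}\noindent
  \refstepcounter{egapar}\textbf{\theegapar.} \ignorespaces}
\newcommand{\sA}{\mathscr{A}}\newcommand{\sB}{\mathscr{B}}
\newcommand{\sD}{\mathscr{D}}\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}\newcommand{\sK}{\mathscr{K}}
\newcommand{\sM}{\mathscr{M}}\newcommand{\sN}{\mathscr{N}}
\newcommand{\sO}{\mathscr{O}}\newcommand{\sP}{\mathscr{P}}
\newcommand{\sQ}{\mathscr{Q}}\newcommand{\sR}{\mathscr{R}}
\newcommand{\sT}{\mathscr{T}}\newcommand{\sV}{\mathscr{V}}
\newcommand{\hO}{\widehat{\sO}}\newcommand{\Ola}{\sO^{\mathrm{la}}}
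\newcommand{\fg}{\mathfrak{g}}\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ho}{\mathbin{\hat\otimes}}\newcommand{\Lo}{\otimes^{\mathbf{L}}}
\newcommand{\sHom}{\mathcal{H}\kern-.5pt om}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Loc}{Loc}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\title{\large\bf Grothendieck duality and the localization of completed cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the direct image, along the Hodge--Tate period map, of the sheaf of locally analytic functions on a Shimura variety is the Grothendieck dual of a coadmissible equivariant $\sD$-module. At regular infinitesimal characters this module is the localization of completed homology in the sense of Ardakov, which answers a question of Pan. For compact Shimura varieties and for curves the module is locally projective, and it is the reflexive hull of the localization at all infinitesimal characters. In these cases, middle-degree completed cohomology with its Sen operator therefore determines coherent cohomology in every weight.
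\end{abstract}
\tableofcontents

\section{Introduction}

\egapar There are two $p$-adic descendants of the localization theorem of Beilinson and Bernstein \cite{BB81}. The first belongs to representation theory. Ardakov \cite{Ard} localizes the duals of admissible locally analytic representations \cite{ST} to \emph{coadmissible equivariant $\sD$-modules} on the rigid-analytic flag variety. The second belongs to arithmetic, and concerns the locally analytic vectors $\tilde H^{j,\mathrm{la}}$ in Emerton's completed cohomology \cite{Eme} of a Shimura variety, with coefficients in $C=\mathbf{C}_p$. Let $\tilde X$ be the compactified Shimura variety of infinite level at $p$, let $\pi:\tilde X\to Y$ be the Hodge--Tate period map \cite{Sch,RCb}, and let $\Ola$ be the sheaf of locally analytic functions on $\tilde X$.

\begin{thm}[Pan \cite{Pan22}, Rodr\'iguez Camargo \cite{RCb}]
One has $H^j(\tilde X,\Ola)\cong\tilde H^{j,\mathrm{la}}$. The bundle $\fn^0$ of nilpotent radicals on $Y$ acts by zero on $\Ola$, so that $R\pi_*\Ola$ is a complex of twisted $\sD$-modules.
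\end{thm}

\noindent Pan suggested that the two constructions should be exchanged by a Serre duality \cite[Remark 4.2.10]{Pan22}. Soor \cite[\S1]{Soo} observes that this calls for Grothendieck duality, since $\Ola$ is not coherent, and proposes it as the first potential application of his duality theory. The question is raised again in the survey \cite[\S2.2]{Pan26}, which adds that $\Ola$ involves all infinitesimal characters at once and that $Y$ is in general only a partial flag variety. In this article we answer it.

\egapar Two difficulties have to be overcome. The first is finiteness. Ardakov's modules are, in a suitable sense, locally finitely generated over a ring of differential operators. Completed cohomology is admissible for a topological reason, namely that a Shimura variety is homotopy equivalent to a finite complex, and this reason cannot be localized on $Y$.

The second is that at a singular infinitesimal character there are non-zero $\sD$-modules without cohomology. We will see that the expected comparison is false there. For the modular curve, every form of weight one obstructs it. The statement therefore has to be corrected as well as proved.

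\egapar\label{par:setup} Fix a Shimura datum with group $G$ and of dimension $d\geqslant1$. I assume that the centre of $G$ has the same split rank over $\mathbf{Q}$ and over $\mathbf{R}$. \emph{The datum need not be of abelian type, and $p$ is arbitrary.} Fix a neat tame level $K^p$ and a compact open subgroup $K\subseteq G(\mathbf{Q}_p)$ which is small in the sense of Paragraph \ref{par:rings}. Let $\mathrm{Sh}$ be the Shimura variety of level $K^pK$, put $\Lambda=\mathbf{Z}_p[[K]]$, and let $\tilde C_\bullet$ be a bounded complex of finite free $\Lambda$-modules, obtained from a cell structure, which computes completed homology $\tilde H_\bullet$. We write the distribution algebra as a limit $D(K,C)=\lim_nD_n$ of Noetherian Banach algebras, and $\omega$ denotes the canonical bundle of $Y$.

\begin{thm}\label{thm:main}
There is a coadmissible $K$-equivariant $\sD$-module $\sM=(\sM_n)_n$ on $Y$ with the following properties.
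\begin{enumerate}[(i)]
\item $R\pi_*\Ola$ is the Grothendieck dual of $\sM$. That is, for every standard affinoid $U\subseteq Y$ and every $K$-stable rational subdomain $U'\subseteq U$ there is a natural $\sO(U')$-linear and $K$-equivariant equivalence
\[
R\Gamma(\pi^{-1}U',\Ola)\simeq\colim_nR\Hom^{\mathrm{cts}}_{\sO(U)}\big(\sM_n(U),\omega(U')\big).
\]
\item One has $R\Gamma(Y,\sM_n)\simeq D_n\otimes_\Lambda\tilde C_\bullet[-d]$. In particular $\lim_nH^i(Y,\sM_n)$ is the dual of $\tilde H^{d-i,\mathrm{la}}$.
\item The morphism $\mathbf{L}\Loc(D_n\otimes_\Lambda\tilde C_\bullet[-d])\to\sM_n$ is an equivalence away from the singular infinitesimal characters. The morphism
\[
c:\Loc(D_n\otimes_\Lambda\tilde H_d)\to\sM_n
\]
is an isomorphism at every regular dominant character.
\item If $\mathrm{Sh}$ is compact or is a curve, then each $\sM_n$ is locally projective, and $R^i\pi_*\Ola=0$ for $i>0$.
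\item The dual $c^*$ of $c$ is an isomorphism. Hence, in the situation of (iv),
\[
\sM_n\cong\Loc(D_n\otimes_\Lambda\tilde H_d)^{**}.
\]
\end{enumerate}
\end{thm}

\egapar Here is what the terms in the Theorem mean.

Each $\sM_n$ is a coherent module over a sheaf $\sD_n$ of Banach algebras, which is Ardakov's sheaf with no infinitesimal character imposed (Definition \ref{defn:coadm}). Projectivity in (iv) and duals in (v) are taken over $\sD_n$.

In (i), the standard affinoids are defined in Paragraph \ref{par:flag}; they cover $Y$. The functor $R\Hom^{\mathrm{cts}}$ is computed by a resolution by projective Banach modules. The right side is thus the Ind-Banach dual of the pro-Banach module $\sM(U)$.

In (iii), $\Loc$ is left adjoint to global sections. The centre $Z$ of the enveloping algebra of the Levi subgroup attached to $Y$ lies in the centre of $\sD_n$, and it acts on completed homology through (ii). The two assertions are statements about localizations of $Z$, made precise in Proposition \ref{prop:regular}. In the situation of (iv), the action of $Z$ on middle homology is determined by the Sen operator (Paragraph \ref{par:sen}).

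\egapar Parts (i)--(iii) are the comparison which Pan asked for. Parts (iv) and (v) go beyond it: they show that the single group $\tilde H^{d,\mathrm{la}}$, with its action of $K$ and its Sen operator, determines the sheaf $\pi_*\Ola$. In \S\ref{sec:bonus} we deduce, in the situation of (iv), that
\begin{equation}\label{eq:intro}
H^i(X,\sV^{\mathrm{can}})\cong\Ext^i_{\sD_n}\big(\Loc(D_n\otimes_\Lambda\tilde H_d)^{**},\,\omega\otimes\sV\big)
\end{equation}
for every automorphic vector bundle $\sV^{\mathrm{can}}$ on the compactification $X$ of $\mathrm{Sh}$, every $i$, and $n\gg0$. This includes the irregular weights, such as weight one, which Eichler--Shimura theory does not reach.

I do not claim (iv) for non-compact Shimura varieties of dimension at least two. I also keep track only of the action of $K$, which is where the finiteness conditions are imposed.

\egapar The main outside ingredient is the geometric Sen theory of Pan and Rodr\'iguez Camargo \cite{Pan22,RCa,RCb}, which builds on Berger--Colmez \cite{BC}. Pilloni \cite{Pil} and Boxer--Calegari--Gee--Pilloni \cite{BCGP} use it to turn equivariant sheaves on $Y$ into sheaves on the Shimura variety. Our $\sM$ is obtained by applying their construction to the ring $\sD_n$ itself, pushing forward and dualizing. Lan and Pan \cite{LP} combine a Kodaira vanishing theorem of Bhatt with the translation argument of Beilinson--Bernstein to obtain vanishing below the middle degree. We use their Kodaira vanishing once, to see that $\sM$ sits in a single degree in the cases not covered by (iv). The cohomology of $\Ola$ had previously been computed on $Y$ for curves \cite{Pan22} and in Hodge type \cite{Aok}, where $\pi$ is known to be affine in a suitable sense. Our proof of (iv) uses neither this nor the perfectoidness of $\tilde X$.

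\egapar The article is arranged as follows.

In \S\ref{sec:rings} we define the rings of differential operators. In \S\ref{sec:serre} we prove Serre's theorems with non-commutative Banach coefficients. Since our varieties are projective, this elementary duality can stand in for the general theorem of \cite{Soo}.

In \S\ref{sec:loc} we study localization. Theorem \ref{thm:hull}, which recovers any reflexive module from its global sections, may be of independent interest.

In \S\ref{sec:sen} we prove a finiteness theorem for pro-Kummer-\'etale vector bundles with coefficients in a Banach algebra. In \S\ref{sec:duality} we transfer this finiteness to $Y$ by resolving the diagonal, and prove Theorem \ref{thm:main}.

In \S\ref{sec:bonus} we prove \eqref{eq:intro} and treat weight one.

\section{Equivariant differential operators}\label{sec:rings}

\egapar\label{par:tate} Banach spaces are over $C$, and $W'$ is the continuous dual of $W$. A Banach algebra $A$ is \emph{of Tate type} if $A=A^+[1/p]$, where $A^+$ is a crossed product of a finite group with a topologically free $\sO_C$-algebra $A_0^+$ which is commutative and finitely presented modulo $p$. Put $A_0=A_0^+[1/p]$. We take three facts from \cite[\S4.1]{Ard}.
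\begin{itemize}
\item[$\star$] $A_0$, and hence $A$, is left and right Noetherian.
\item[$\star$] A finitely generated $A_0^+$-module without $p$-torsion is finitely presented and $p$-adically complete.
\item[$\star$] If $A_0^+\to B_0^+$ is flat modulo $p$, then $A_0\to B_0$ is flat.
\end{itemize}
Maps between finitely generated modules over a Noetherian Banach algebra $A$ are strict. It follows that the modules $c_0(I,A)$ of zero sequences are flat.

\egapar\label{par:flag} Let $E\subseteq C$ be a finite extension of $\mathbf{Q}_p$ which splits $G$. The Hodge cocharacter $\mu$ determines a parabolic subgroup $P=MN$ of $G_E$ with $N$ abelian, and $Y=G_E/P$. We use the same letter $Y$ for the associated adic space over $C$. Fix a split reductive model of $G_E$ over $\sO_E$, with Lie algebra $\fg^+\subseteq\fg$. It gives a smooth projective formal model $\mathfrak{Y}$ of $Y$ over $\sO_C$, covered by the Weyl translates of the big cell. We write $Y_w\cong\mathbf{A}^d_E$ for the algebraic cells and $U_w$ for the corresponding unit polydisks. A \emph{standard affinoid} is the generic fibre of an affine open subset of one of the formal cells. Such an open subset is principal, so a standard affinoid meets every $U_w$ in a rational subdomain of $U_w$.

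Let $\sA=\sO_Y\otimes_EU(\fg)$ be the smash product, and let $\fn^0\subseteq\sO_Y\otimes\fg$ be the bundle of nilpotent radicals. Then $\fn^0\cong\Omega^1_Y$, so $\det\fn^0\cong\omega$. The right ideal $\fn^0\sA$ is two-sided, and we put $\sD=\sA/\fn^0\sA$, as in \cite{BK}. On $Y_w$ this is the tensor product of the usual differential operators with $U(\mathfrak{m})$. The centre $Z$ of $U(\mathfrak{m})$ maps to $G$-invariant central sections of $\sD$, and $Z$ is finite free over $Z(\fg)$. Let $\theta\in Z$ be the derivative of $\mu$. Let $\Delta\in Z(\fg)$ be the discriminant, whose zeros are the singular infinitesimal characters.

\egapar\label{par:rings} We assume that $K$ lies in the kernel of $G(\sO_E)\to G(\sO_E/p)$. Then $K$ preserves every open subset of $\mathfrak{Y}$. For $n\geqslant2$ let $K_n\subseteq K$ be the kernel of reduction modulo $p^{n+2}$, and let $\hat U_n$ be the $p$-adic completion of $U(p^n\fg^+)\otimes\sO_C$, with $p$ inverted. The exponential series defines a homomorphism $K_n\to\hat U_n^\times$. Let $D_n$ be the quotient of the skew group ring $\hat U_n\rtimes K$ in which the two copies of $K_n$ are identified. It is a crossed product of $\hat U_n$ with $K/K_n$.

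The maps $D_{n+1}\to D_n$ are flat and compact, the maps $\Lambda[1/p]\to D_n$ are flat, $C[K]$ is dense in $D_n$, and
\[
\lim_nD_n=D(K,C),\qquad\colim_nD_n'=C^{\mathrm{la}}(K,C).
\]
See \cite[\S\S4--5]{ST} and \cite[\S\S4.1, 6.5]{Ard}. We regard $D_n'$ as a left $D_n$-module by right translation.

On $\mathfrak{Y}$ we have the smash product $\sA_n=\sO_{\mathfrak{Y}}[1/p]\ho D_n$ and its quotient $\sD_n=\sA_n/\fn^0\sA_n$. Their sections over a standard affinoid are of Tate type, with finite group $K/K_n$. We write $R\Gamma(Y,-)$ for cohomology on $\mathfrak{Y}$.

\begin{defn}\label{defn:coadm}
A \emph{coadmissible $K$-equivariant $\sD$-module} is a sequence of coherent left $\sD_n$-modules $\sM_n$ together with isomorphisms $\sD_n\otimes_{\sD_{n+1}}\sM_{n+1}\cong\sM_n$.
\end{defn}

\noindent If $Y$ is the full flag variety and $Z$ is specialized at the trivial character, then $\lim_n\sD_n(U)$ becomes Ardakov's completed skew group algebra of $(U,K)$. By \cite[Theorem B]{Ard} one then recovers his notion.

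\egapar If $\sV$ is a $G$-equivariant vector bundle on $\mathfrak{Y}$, the diagonal left action makes $\sV\otimes_{\sO}\sA_n$ into a bimodule. The bimodules $\sA_n(k)=\omega^{-k}\otimes\sA_n$ are invertible. We denote the tensor product of a left or right module with $\sA_n(k)$ by $(k)$, and we do the same for $\sA$.

\begin{lem}\label{lem:koszul}
\begin{enumerate}[(i)]
\item The Koszul complex $\wedge^\bullet\fn^0\otimes\sA_n$ is a bimodule resolution of $\sD_n$. Over a standard affinoid $U$ it is split as a complex of Banach $\sO(U)$-modules.
\item Let $\sQ$ be a complex of right $\sD_n$-modules which is perfect over $\sA_n$. Then $\sQ$ is perfect over $\sD_n$, and
\[
R\sHom_{\sA_n}(\sQ[-d],\omega\otimes\sA_n)\simeq R\sHom_{\sD_n}(\sQ,\sD_n).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i): Let $U\subseteq U_w$, and put $A=\sA_n(U)$ and $B=\sD_n(U)$. Let $\bar\fp^+\subseteq\fg^+$ be the parabolic subalgebra which is opposite to all points of the cell. On the formal cell, $\sO\otimes\fg^+$ is the direct sum of $\sO\otimes\bar\fp^+$ and the integral model of $\fn^0$. Let $\xi_1,\dots,\xi_d$ be $p^n$ times a basis of the latter. These elements commute with each other and with $\sO(U)$. Let $B_1\subseteq A_0$ be the closed subalgebra generated by $\sO(U)$ and $\bar\fp^+$. The Poincar\'e--Birkhoff--Witt theorem gives
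\begin{equation}\label{eq:pbw}
A_0=\widehat{\textstyle\bigoplus}_{\alpha\in\mathbf{N}^d}\,\xi^\alpha B_1=\widehat{\textstyle\bigoplus}_{\alpha\in\mathbf{N}^d}\,B_1\xi^\alpha.
\end{equation}
The first equality proves (i).

(ii): By \eqref{eq:pbw}, $B_1$ maps isomorphically onto $B_0$. Let $Q$ be a complex of $B$-modules which is perfect over $A$, and hence over $A_0$. The composite $Q\to Q\Lo_{A_0}B_0\to Q$ is the identity in the derived category of $A_0$. Restricting to $B_1$, we see that $Q$ is a retract of a perfect complex of $B_0$-modules. By Maschke's argument $Q$ is a retract of $Q\otimes_{B_0}B$, so it is perfect over $B$.

For the formula it is enough, by adjunction, to show that $R\sHom_{\sA_n}(\sD_n,\omega\otimes\sA_n)\simeq\sD_n[-d]$ as bimodules. Compute the left side using (i). Locally we obtain the Koszul complex for right multiplication by the $\xi_i$, which by \eqref{eq:pbw} has cohomology only in degree $d$. Its term of degree $d$ is the endomorphism ring of the invertible bimodule $\omega\otimes\sA_n$, namely $\sA_n$. The image of the last differential is $\sA_n\fn^0=\fn^0\sA_n$, because $\fn^0$ acts by zero on $\omega$.
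\end{proof}

\section{Serre duality with Banach coefficients}\label{sec:serre}

\egapar\label{par:twocases} We need Serre's theorems both on the Shimura variety and on the flag variety, and we treat the two cases together. Let $\mathfrak{T}$ be the completion of a flat projective $\sO_C$-scheme, with ample line bundle $\sO(1)$, whose generic fibre $T$ is smooth of pure dimension $d$. We consider a Banach algebra $A$ and a sheaf of rings $\sB$ on $\mathfrak{T}$ of one of the following kinds:
\begin{enumerate}[(a)]
\item $A$ is any algebra of Tate type, and $\sB=\sO_{\mathfrak{T}}[1/p]\ho A$ is the ordinary completed tensor product;
\item $\mathfrak{T}=\mathfrak{Y}$, $\sO(1)=\omega^{-1}$, $A=D_n$ and $\sB=\sA_n$.
\end{enumerate}
By Paragraph \ref{par:tate}, $\sB$ is a coherent sheaf of rings. The \v{C}ech complex of a vector bundle on $T$ is strict, so $R\Gamma(T,\sB(k))=R\Gamma(T,\sO(k))\otimes_CA$. The classical trace gives a morphism of $A$-bimodules $R\Gamma(T,\omega_T\otimes\sB)\to A[-d]$. In case (b) this uses that $G$ acts trivially on $H^d(Y,\omega)$.

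\begin{prop}\label{prop:serre}
Let $\sN$ be a bounded complex of left or right $\sB$-modules with coherent cohomology sheaves $\mathcal{H}^i$.
\begin{enumerate}[(i)]
\item For $k\gg0$ one has $H^i(T,\sN(k))=H^0(T,\mathcal{H}^i(k))$, and this module generates $\mathcal{H}^i(k)$. Each $H^i(T,\sN)$ is finitely generated over $A$.
\item If $\sN$ is perfect, then $R\Gamma(T,\sN)$ is perfect over $A$, and the trace induces an equivalence
\[
R\Hom_{\sB}(\sN,\omega_T\otimes\sB)[d]\simeq R\Hom_A(R\Gamma(T,\sN),A).
\]
\end{enumerate}
\end{prop}

\begin{proof}
We first show that a coherent module $\sN$ is generated by global sections after a twist. For this we may assume that the finite group in the definition of $A$ is trivial.

We construct a lattice $\sN^+\subseteq\sN$, locally finitely generated over $\sB^+=\sO_{\mathfrak{T}}\ho A^+$, by the usual gluing argument. Lattices exist on the members of a finite affine cover. Given lattices $\sN_1$ and $\sN_2$ on two open subsets, rescale so that $p^m\sN_2\subseteq\sN_1\subseteq\sN_2$ on the overlap. There, $\sN_1/p^m\sN_2$ is generated over $\sB^+$ by a quasi-coherent $\sO_{\mathfrak{T}}$-submodule of finite type. This extends to a submodule of finite type of the quasi-coherent sheaf $\sN_2/p^m$. The preimage in $\sN_2$ of its $\sB^+$-span glues to $\sN_1$.

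By Paragraph \ref{par:tate}, $\sN^+/p$ is a finitely presented sheaf on a projective scheme over $A^+/p$. Finitely presented algebras over $\sO_C/p$ are coherent, so Serre's theorems apply: for $k\gg0$ the sheaf $\sN^+(k)/p$ is globally generated and has vanishing $H^1$. Its sections therefore lift modulo every power of $p$. The limits of these lifts generate $\sN^+(k)$, by Nakayama's lemma.

Hence every coherent module has a left resolution by finite sums of modules $\sB(-k)$. As $\mathfrak{T}$ has finite cohomological dimension, descending induction gives the finite generation of cohomology, and the vanishing of higher cohomology after a large twist. The hypercohomology spectral sequence now gives (i).

If $\sN$ is perfect, then $R\Gamma(T,\sN)$ has finite Tor-dimension, because the sections of $\sB$ over an affine open are flat over $A$. So it is perfect by (i). For $\sN=\sB(-k)$ the duality morphism is classical Serre duality tensored with $A$. The general case follows by taking resolutions.
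\end{proof}

\section{Localization}\label{sec:loc}

\egapar\label{par:bb} In this section we determine how much of a coherent $\sD_n$-module is seen by its global sections. We begin with the algebraic theory. Let $q:F\to Y$ be the projection from the full flag variety, and let $\sD_F$ be the analogue of $\sD$ on $F$. Its centre is the symmetric algebra $S$ of the Cartan subalgebra, which is finite free over $Z$. A prime of $S$ defines a weight over its residue field. We call the prime \emph{regular} or \emph{dominant} if this weight is so in the sense of \cite{BB81}; both properties pass to smaller primes. A prime of $Z$ is \emph{regular dominant} if it lies under a regular dominant prime of $S$.

We use the following results of \cite{BB81,BB83}. One has $R\Gamma(F,\sD_F)=U(\fg)\otimes_{Z(\fg)}S$. On quasi-coherent twisted $\sD$-modules of a fixed weight, $\Gamma$ is exact if the weight is dominant, and $R\Gamma$ is conservative if the weight is regular. The first result, applied to $M$, gives $Rq_*\sD_F=\sD\otimes_ZS$. By faithful flatness, $R\Gamma(Y,\sD)$ is then $\tilde U:=U(\fg)\otimes_{Z(\fg)}Z$.

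Put $\tilde D_n=D_n\otimes_{Z(\fg)}Z$. Comparing the Koszul resolutions of $\sD(-k)$ and $\sD_n(-k)$ term by term, we find
\begin{equation}\label{eq:basechange}
R\Gamma(Y,\sD_n(-k))\simeq D_n\Lo_{U(\fg)}R\Gamma(Y,\sD(-k))\simeq\tilde D_n\Lo_{\tilde U}R\Gamma(Y,\sD(-k)).
\end{equation}
In particular $R\Gamma(Y,\sD_n)=\tilde D_n$. We define $\Loc=\sD_n\otimes_{\tilde D_n}(-)$.

\begin{prop}\label{prop:regular}
Let $\sN$ be a coherent left $\sD_n$-module.
\begin{enumerate}[(i)]
\item The counit $\mathbf{L}\Loc R\Gamma(Y,\sN)\to\sN$ becomes an equivalence after inverting $\Delta$.
\item After localizing at a regular dominant prime of $Z$, the groups $H^i(Y,\sN)$ vanish for $i>0$, and $\Loc\Gamma(Y,\sN)\to\sN$ is an isomorphism.
\end{enumerate}
The same holds for coherent $\sD$-modules.
\end{prop}

\begin{proof}
By Proposition \ref{prop:serre}, $\sN$ has a left resolution by finite sums of modules $\sD_n(-k)$. The functors $R\Gamma$ and $\mathbf{L}\Loc R\Gamma$ are bounded above. So by \eqref{eq:basechange} it suffices to prove (i), and the vanishing in (ii), for the algebraic module $\sT=\sD(-k)$. The isomorphism in (ii) then follows from (i) by taking $H^0$. We will use twice that a complex over a commutative Noetherian ring is zero if all of its derived fibres are zero \cite[Lemma 2.12]{Nee}.

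(i): The cone $\sQ$ of the counit for $\sT$ has $R\Gamma(Y,\sQ)=0$. Put $\sQ_F=\sD_F\Lo_{q^{-1}\sD}q^{-1}\sQ$. Then $Rq_*\sQ_F=\sQ\otimes_ZS$, so $R\Gamma(F,\sQ_F)=0$. Hence the derived fibre of $\sQ_F$ at every regular prime of $S$ is zero. Thus $\sQ_F[1/\Delta]=0$, and so $\sQ[1/\Delta]=0$.

(ii): The complex $R\Gamma(Y,\sT)\otimes_ZS=R\Gamma(F,\sD_F\otimes q^*\omega^k)$ has finitely generated cohomology over the Noetherian ring $U(\fg)\otimes_{Z(\fg)}S$. Localize it at a regular dominant prime $\mathfrak{P}$, and suppose that its highest non-zero cohomology module $H$ lies in positive degree. For every prime $\mathfrak{Q}\subseteq\mathfrak{P}$, exactness of $\Gamma$ gives $\mathfrak{Q}H_{\mathfrak{Q}}=H_{\mathfrak{Q}}$. By the Artin--Rees lemma for centrally generated ideals, the same equality holds for every subquotient of a finite sum of copies of $H_{\mathfrak{Q}}$. The modules $\operatorname{Tor}^S_i(H,\kappa(\mathfrak{Q}))$ are such subquotients and are killed by $\mathfrak{Q}$, so they vanish. Hence $H=0$, a contradiction.
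\end{proof}

\egapar At singular characters the counit need not be surjective. However, the Grothendieck--Springer map contracts no divisor, and a reflexive sheaf can be recovered from its direct image under such a map. We now quantize this familiar fact.

\begin{lem}\label{lem:codim2}
Let $\sQ_k$ be the quotient of $\sT=\sD(-k)$ by the submodule generated by its global sections. Then $\mathcal{E}xt^1_{\sD}(\sQ_k,\sD)=0$.
\end{lem}

\begin{proof}
For the order filtration, $\gr\sD$ is the sheaf of functions on the smooth variety $\tilde\fg=G\times^P\fp$. The proper map $m:\tilde\fg\to\fg$ is finite over the set $\fg^{\mathrm{reg}}$ of regular, not necessarily semisimple, elements. The complement of $m^{-1}(\fg^{\mathrm{reg}})$ has codimension at least two. Indeed, the non-regular elements of a Borel subalgebra $\mathfrak{b}$ lie in the union of the root hyperplanes, and each of these hyperplanes contains a regular nilpotent element. This proves the claim for $G\times^B\mathfrak{b}$, which surjects onto $\tilde\fg$ and has the same dimension.

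Let $H$ be the first cohomology of the Rees module of $\sT$. It is a graded module, bounded below, over the Rees algebra of $U(\fg)$, whose parameter we call $t$. We have
\[
0\to\gr\Gamma(Y,\sT)\to\Gamma(Y,\gr\sT)\to H[t]\to0,\qquad H/tH\subseteq H^1(Y,\gr\sT).
\]
The module $H^1(Y,\gr\sT)$ is finitely generated over $\sO(\fg)$ and vanishes on $\fg^{\mathrm{reg}}$. Hence $H$ is finitely generated. Its $t$-power torsion submodule $H_{\mathrm{tor}}$ therefore has a finite filtration by quotients of $H_{\mathrm{tor}}/t\subseteq H/tH$. So $H[t]$ vanishes on $\fg^{\mathrm{reg}}$ too.

Since $m$ is finite over $\fg^{\mathrm{reg}}$, it follows that $\gr\Gamma(Y,\sT)$ generates $\gr\sT$ over $m^{-1}(\fg^{\mathrm{reg}})$. Thus $\gr\sQ_k$ is supported in codimension at least two, and $\mathcal{E}xt^1(\gr\sQ_k,\gr\sD)=0$. The spectral sequence of a good filtration gives the Lemma.
\end{proof}

\begin{thm}\label{thm:hull}
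Let $\sN$ be a coherent left $\sD_n$-module, and write $(-)^*=\sHom_{\sD_n}(-,\sD_n)$. Then the dual of the counit $c:\Loc\Gamma(Y,\sN)\to\sN$ is an isomorphism.
\end{thm}

\begin{proof}
Let $U\subseteq U_w$ be standard, and put $B=\sD_n(U)$ and $B^{\mathrm{alg}}=\sD(Y_w)$. The map $B^{\mathrm{alg}}\to B$ is flat on both sides. Indeed, it is composed of the $p$-adic completion of a Noetherian $\sO_E$-algebra (with $p$ inverted), the completed extension of scalars to $C$, the restriction from $U_w$ to $U$, and a finite free extension. The middle two steps are flat by Paragraph \ref{par:tate}. In particular $B$ is torsion-free over $Z$.

The zero ideal of $Z$ is regular dominant. By Proposition \ref{prop:regular}(ii), the kernel and the cokernel of $c$ are $Z$-torsion, so they have no non-zero maps to $\sD_n$. It remains to show that $\Ext^1_B(Q,B)=0$, where $Q$ is the module of sections over $U$ of the cokernel.

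Choose a surjection $\sD_n(-k)^r\to\sN$. It carries global sections to global sections, so $Q$ is a quotient of $(B\otimes_{B^{\mathrm{alg}}}Q_k)^r$, where $Q_k=\sQ_k(Y_w)$. By Proposition \ref{prop:regular}(ii) again, some non-zero $z\in Z$ kills $Q_k$. The sequence $0\to B\xrightarrow{z}B\to B/z\to0$ gives
\[
\Ext^1_B(Q,B)=\Hom_B(Q,B/z)\subseteq\Hom_{B^{\mathrm{alg}}}(Q_k,B/z)^r=\Ext^1_{B^{\mathrm{alg}}}(Q_k,B)^r.
\]
The last group is zero by flatness and Lemma \ref{lem:codim2}.
\end{proof}

\section{Geometric Sen theory with coefficients}\label{sec:sen}

\egapar We return to the setting of Paragraph \ref{par:setup}. Let $X$ be the adic space over $C$ of a smooth projective toroidal compactification of $\mathrm{Sh}$ whose boundary has simple normal crossings. By the assumption on the centre, the tower at $p$ is a pro-Kummer-\'etale $K$-torsor $\tilde X\to X$. Let $\nu$ and $\lambda$ be the projections from the pro-Kummer-\'etale site to the Kummer-\'etale site and to the analytic site. Put $L=\Omega^d_X(\log)$. Tate twists are ignored.

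For a Banach space $W$, the sheaf $\hO\ho W$ is acyclic on every log affinoid perfectoid $T$, with sections $\hO(T)\ho W$, and the integral version of this holds up to almost zero modules \cite[\S5.4]{DLLZ}. If $W$ is a Banach left $D_n$-module, we let $\sE(W)$ be the descent of $\hO\ho W$ from $\tilde X$ to $X$ along the diagonal action of $K$. In the same way, a $K$-equivariant sheaf $\sV$ of Banach $\sO_Y$-modules gives a sheaf $\sE(\sV)$, the descent of $\hO\ho_{\sO_Y}\sV$. Thus $\sE(D_n)=\sE(\sA_n)$.

An $\hO$-module is \emph{small} if it has a $p$-adically complete $\hO^+$-lattice which is free modulo $p$. A \emph{toric affinoid} $V=\operatorname{Spa}(R)$ is one with a chart to a product of tori and disks which is a composite of rational embeddings and finite \'etale maps, the boundary being cut out by the disk coordinates. Extracting $p^m$-th roots of the coordinates gives finite free $R$-algebras $R_m$. In the limit we obtain a perfectoid cover $V_\infty=\operatorname{Spa}(R_\infty)$ with group $\Gamma=\mathbf{Z}_p^d$. The inclusion $R_m\subseteq R_\infty$ has a continuous $R_m$-linear retraction.

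\begin{thm}[Rodr\'iguez Camargo]\label{thm:recall}
\begin{enumerate}[(i)]
\item Let $\sF$ be small on a toric affinoid $V$, and let $S_m\subseteq\sF(V_\infty)$ be the space of $p^m\Gamma$-analytic vectors. For $m\gg0$ one has $R_\infty\ho_{R_m}S_m=\sF(V_\infty)$ and $R\Gamma(\Gamma,S_m)\simeq R\Gamma(V,\sF)$.
\item A locally small sheaf $\sF$ has a functorial Higgs field $\sF\to\sF\otimes\Omega^1_X(\log)$, which is zero if $\sF$ comes from a vector bundle on $X$. One has $R^i\nu_*\sF=\nu_*\mathcal{H}^i(\sF\otimes\Omega^\bullet_X(\log))$.
\item If $\sV$ is the equivariant bundle attached to a representation of $M$, then $\sE(\sV)\cong\hO\otimes\sV^{\mathrm{can}}$, where $\sV^{\mathrm{can}}$ is the canonical extension of the corresponding automorphic bundle. One has $\sE(\fn^{0,\vee})\cong\hO\otimes\Omega^1_X(\log)$, and the Higgs field of $\sE(D_n)$ is the action of $\fn^0$ by left multiplication. In particular $\sE(\omega^{-1})\cong\hO\otimes L$.
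\item The complex $\colim_nR\lambda_*\sE(D_n')$ is concentrated in degree zero, and it is the derived direct image of $\Ola$ along $|\tilde X|\to|X|$.
\end{enumerate}
\end{thm}

\begin{proof}
Parts (i) and (ii) are proved in \cite[\S\S2.4--2.5, 3.2--3.3]{RCa}. Part (iii) is proved in \cite[\S\S4--5]{RCb}. Part (iv) is the local statement from which \cite[Theorem 6.2.6]{RCb} is deduced in \cite[\S6.2]{RCb}.
\end{proof}

\begin{thm}[Lan--Pan]\label{thm:kodaira}
For $k\geqslant1$ and $j<d$ one has $H^j(\tilde X,\Ola\otimes L^{-k})=0$.
\end{thm}

\begin{proof}
The line bundle $L$ is semiample, and a power of it immerses $\mathrm{Sh}$ in projective space. For such a line bundle, \cite[\S2.1]{LP} proves this vanishing with coefficients in any unitary Banach representation of $K$. One concludes by Theorem \ref{thm:recall}(iv); see \cite[\S\S1.2, 4]{LP}.
\end{proof}

\begin{defn}
Let $A$ be of Tate type. An \emph{$A$-bundle} is a pro-Kummer-\'etale sheaf of right $\hO\ho A$-modules on $X$ which becomes free of finite rank on the preimages in $\tilde X$ of the members of an open cover of $X$.
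\end{defn}

\begin{prop}\label{prop:finite}
Let $\sF$ be an $A$-bundle.
\begin{enumerate}[(i)]
\item Locally on $X$, the complex $R\lambda_*\sF$ is a retract of a complex of finite free $\sO_X\ho A$-modules placed in degrees $[0,d]$.
\item $R\Gamma(X,\sF)$ is a perfect complex of right $A$-modules.
\item For every Banach left $A$-module $W$, the natural map $R\Gamma(X,\sF)\Lo_AW\to R\Gamma(X,\sF\ho_AW)$ is an equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
(i): Let $V\subseteq X$ be a toric affinoid on whose preimage $\sF$ has a basis, say of cardinality $r$. The descent datum is a continuous cocycle on $K$, so it is congruent to $1$ modulo $p$ on an open normal subgroup $K'$. By Abhyankar's lemma \cite[\S4.2]{DLLZ}, the cover of $V$ of level $K'$ becomes \'etale after extracting roots of the boundary coordinates. We obtain a finite flat Galois Kummer-\'etale cover $V'=\operatorname{Spa}(R)\to V$, with $V'$ toric, over which $\sF$ has a lattice $\sF^+$ with $\sF^+/p\cong(\sO^+/p\otimes A^+/p)^r$. In particular $\sF$ is small on $V'$.

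The group $H^1(V'_\infty,\sF^+)$ is almost zero. Hence the basis of $\sF^+/p^{1/2}$ lifts to $\sF^+(V'_\infty)$, and $\sF(V'_\infty)$ is free of rank $r$ over $R_\infty\ho A$. The spaces $S_m$ of Theorem \ref{thm:recall}(i) are stable under $A$, and their union is dense. Bases form an open set, so for $m\gg0$ there is a basis contained in $S_m$. The resulting map $(R_m\ho A)^r\to S_m$ becomes an isomorphism after applying $R_\infty\ho_{R_m}(-)$. It is a retract of this base change, so it is itself an isomorphism.

Therefore $R\Gamma(V',\sF)$ is the Koszul complex of $\gamma_1-1,\dots,\gamma_d-1$ on $S_m$, where the $\gamma_i$ generate $\Gamma$. Its terms are finite projective over $\sO(V)\ho A$. Given a rational subdomain of $V$, take $m$ large enough for both affinoids. The same basis then serves for both, so the complex is compatible with base change to rational subdomains. Finally, $R\Gamma(V,\sF)$ is the direct summand of $R\Gamma(V',\sF)$ on which the finite Galois group acts trivially.

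(ii): After an admissible blow-up, a projective formal model of $X$ has an open cover refining the one found in (i). By Tate acyclicity, $R\lambda_*\sF$ then defines a perfect complex on this model. Apply Proposition \ref{prop:serre}(ii) in case (a).

(iii): A hypercover by log affinoid perfectoids which trivialize $\sF$ represents $R\Gamma(X,\sF)$ by a complex $Q^\bullet$ of Banach $A$-modules. By (ii) there is a quasi-isomorphism $P^\bullet\to Q^\bullet$ from a bounded complex of finite projective modules. It is continuous, and its cone is strictly exact by the open mapping theorem. So the cone remains exact after applying $c_0(I,-)$. This proves the claim for $W=c_0(I,A)$.

In general let $\Phi(W)$ be the cone of the map in question. It lies in degrees at most $N$, for some $N$ independent of $W$. Indeed, on a toric affinoid the cohomology of $\sF\ho_AW$ is the continuous cohomology of a Banach representation of $K\times\hat{\mathbf{Z}}^d$, and this vanishes above degree $\dim K+d$. Choose a strict exact sequence $0\to W_1\to c_0(I,A)\to W\to0$. It remains exact after applying $\sF\ho_A(-)$, which is locally the functor $(\hO\ho_C-)^r$. Hence $\Phi(W)\simeq\Phi(W_1)[1]$. Iterating, we find $\Phi(W)=0$.
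\end{proof}

\section{Duality}\label{sec:duality}

\egapar For a $K$-stable open subset $U\subseteq Y$, let $X_U\subseteq X$ be the open subset whose preimage is $\pi^{-1}U$. Since $K$ preserves the open subsets of $\mathfrak{Y}$, this defines a morphism $\bar\pi$ to $\mathfrak{Y}$ from each of the sites of $X$. Right multiplication commutes with the descent datum of $\sE(D_n)=\sE(\sA_n)$. Hence
\[
\sP_n:=R\bar\pi_*\sE(D_n)
\]
is a complex of right $\sA_n$-modules, with $R\Gamma(U,\sP_n)=R\Gamma(X_U,\sE(D_n))$.

The next Proposition is the key step. Although $X_U$ is not proper, a resolution of the diagonal, in the manner of Beilinson \cite{Bei}, expresses its cohomology as cohomology of the whole of $X$ with coefficients in the larger algebra $\sA_n(U)$.

\begin{prop}\label{prop:key}
Let $U$ be a standard affinoid and put $A=\sA_n(U)$.
\begin{enumerate}[(i)]
\item $R\Gamma(U,\sP_n)$ is perfect over $A$.
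\item Let $U'\subseteq U$ be a $K$-stable rational subdomain such that the action of $K$ on $\sO(U')$ extends to $D_n$. (This is automatic if $U'$ is standard, and it always holds for $n\gg0$.) Then for every Banach left $D_n$-module $W$,
\[
R\Gamma(U,\sP_n)\Lo_A\big(\sO(U')\ho W\big)\xrightarrow{\ \sim\ }R\Gamma(X_{U'},\sE(W)).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Choose a finite resolution $\sK_\bullet$ of the structure sheaf of the diagonal of $Y\times Y$ by $G$-equivariant vector bundles. By the Quillen--Suslin theorem, each $\sK_i$ is trivial on a product of two cells. For a log affinoid perfectoid $T$ over $\pi^{-1}U_w$, put
\[
\sF_i(T)=\hO(T)\ho_{\sO(U_w)}\sK_i(U_w\times U)\ho_{\sO(U)}A.
\]
This is finite free over $\hO(T)\ho A$, and it does not depend on $w$. The group $K$ acts diagonally, by left multiplication on the last factor. By descent we obtain a bounded complex $\sF_\bullet$ of $A$-bundles on $X$.

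Put $W_{U'}=\sO(U')\ho W$, and let $j:X_{U'}\to X$ be the inclusion. I claim that restriction to the diagonal gives an equivalence
\begin{equation}\label{eq:graph}
\sF_\bullet\ho_AW_{U'}\xrightarrow{\ \sim\ }Rj_*j^*\sE(W).
\end{equation}
The sections of the left side over $T$ form the complex
\[
\hO(T)\ho_{\sO(U_w)}\sK_\bullet(U_w\times U')\ho W.
\]
Now $\sK_\bullet(U_w\times U')$ is a resolution of $\sO(U_w\cap U')$ by projective Banach $\sO(U_w)$-modules. So, before tensoring with $W$, this complex is the derived completed base change to $\hO(T)$ of the rational localization $\sO(U_w)\to\sO(U_w\cap U')$.

A rational localization is a composite of localizations of the form $R\to R\langle x\rangle/(x-f)$ and $R\to R\langle x\rangle/(1-fx)$. When $R$ is uniform, multiplication by $x-f$ or $1-fx$ on $R\langle x\rangle$ is injective with closed image \cite[Lemma 2.8.8]{KL}. This applies both to reduced affinoid algebras and to perfectoid algebras. Hence the derived base change is $\hO(T')$, in degree zero, where $T'\subseteq T$ is the preimage of $U'$. The functor $(-)\ho W$ preserves strict exactness, and $T'$ is log affinoid perfectoid. This proves \eqref{eq:graph}.

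Taking $U'=U$ and $W=D_n$ in \eqref{eq:graph} gives an $A$-linear equivalence $R\Gamma(X,\sF_\bullet)\simeq R\Gamma(U,\sP_n)$. So (i) follows from Proposition \ref{prop:finite}(ii), and (ii) follows from Proposition \ref{prop:finite}(iii) and \eqref{eq:graph}.
\end{proof}

\egapar\label{par:defM} Apply Proposition \ref{prop:key} with $U'$ standard and $W=D_n$, and then with $U'=U$ and $W=D_{n-1}$. We find that $\sP_n$ is a perfect complex of $\sA_n$-modules, and that $\sP_n\Lo_{\sA_n}\sA_{n-1}\simeq\sP_{n-1}$. We define
\[
\sM_n:=R\sHom_{\sA_n}(\sP_n,\omega\otimes\sA_n).
\]
For the moment this is a perfect complex of left $\sA_n$-modules, compatible with base change in $n$.

By Theorem \ref{thm:recall}(iii) and Lemma \ref{lem:koszul}(i), the Higgs complex of $\sE(D_n)$ has a single cohomology sheaf, namely $\sE(\omega^{-1}\otimes\sD_n)$ in degree $d$. By Theorem \ref{thm:recall}(ii),
\[
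R\nu_*\sE(D_n)\simeq\sN_n[-d],\qquad\text{where }\sN_n:=\nu_*\sE(\omega^{-1}\otimes\sD_n).
\]
By functoriality this respects the right action of $\bar\pi^{-1}\sA_n$, which on $\sN_n$ factors through $\bar\pi^{-1}\sD_n$. Thus $\sP_n[d]\simeq R\bar\pi_*\sN_n$ is a complex of $\sD_n$-modules. By Lemma \ref{lem:koszul}(ii) it is perfect over $\sD_n$, and
\begin{equation}\label{eq:dualD}
\sM_n\simeq R\sHom_{\sD_n}(R\bar\pi_*\sN_n,\sD_n).
\end{equation}

\begin{lem}\label{lem:global}
For every $k\in\mathbf{Z}$ there is an equivalence
\begin{equation}\label{eq:global}
R\Gamma(Y,\sM_n(k))[d]\simeq R\Hom_{D_n}\big(R\Gamma(X,L^{-k}\otimes\sE(D_n)),D_n\big).
\end{equation}
Moreover $H^{d-i}(\tilde X,\Ola\otimes L^{-k})\cong\colim_nH^i(Y,\sM_n(k))'$, and the transition maps in this colimit are injective.
\end{lem}

\begin{proof}
By Theorem \ref{thm:recall}(iii) one has $\sP_n(-k)\simeq R\bar\pi_*(L^{-k}\otimes\sE(D_n))$. So \eqref{eq:global} is Proposition \ref{prop:serre}(ii), in case (b), applied to $\sP_n(-k)$.

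Represent $R\Gamma(X,L^{-k}\otimes\sE(D_n))$ by a bounded complex $P_n$ of finite projective $D_n$-modules, with $D_n$-linear dual $P_n^*$. By Proposition \ref{prop:finite}(iii),
\[
R\Gamma(X,L^{-k}\otimes\sE(D_n'))\simeq P_n\otimes_{D_n}D_n'=(P_n^*)'.
\]
The complex $P_n^*$ is a strict complex of Banach spaces of countable type, so it is split over $C$ and its cohomology commutes with duals. Theorem \ref{thm:recall}(iv) now gives the isomorphism.

Proposition \ref{prop:finite}(iii) also gives $P_{n+1}\otimes D_n\simeq P_n$. Since $D_{n+1}\to D_n$ is flat with dense image, the maps $H^i(P_{n+1}^*)\to H^i(P_n^*)$ have dense image. Their duals are therefore injective.
\end{proof}

\begin{prop}\label{prop:projective}
The complex $\sM_n$ is concentrated in degree zero. If $\mathrm{Sh}$ is compact or is a curve, then $\sM_n(U)$ is a finite projective $\sD_n(U)$-module for every standard affinoid $U$.
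\end{prop}

\begin{proof}
We begin with the second assertion. In that case $L$ is ample on $X$. Put $\sR=R\lambda_*\sE(D_n)$, and let $\sR^*$ be its dual over $\sO_X\ho D_n$. By Proposition \ref{prop:finite}(i), $\sR$ lies in degrees at most $d$ and $\sR^*$ lies in degrees at most $0$. Choose the formal model in the proof of Proposition \ref{prop:finite}(ii) so that the generic fibre of $\sO(1)$ is a power of $L$. Let $k$ be sufficiently large and divisible. We have
\[
R\Gamma(Y,\sP_n(k))\simeq R\Gamma(X,\sR\otimes L^k),\qquad
R\Gamma(Y,\sM_n(k))\simeq R\Gamma(X,\sR^*\otimes\omega_X\otimes L^k).
\]
The second equivalence combines \eqref{eq:global} with Proposition \ref{prop:serre}(ii) on $X$. By Proposition \ref{prop:serre}(i) on $X$, the first complex lies in degrees at most $d$ and the second in degrees at most $0$. By Proposition \ref{prop:serre}(i) on $Y$, both $\sP_n[d]$ and $\sM_n$ then lie in degrees at most $0$. By \eqref{eq:dualD} they are mutually dual perfect complexes over $\sD_n$. A perfect complex in non-positive degrees whose dual is also in non-positive degrees is a finite projective module in degree zero.

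In general, let $k\geqslant1$. The group $H^j(\tilde X,\Ola\otimes L^{-k})$ vanishes for $j<d$ by Theorem \ref{thm:kodaira}. It vanishes for $j>d$ by Theorem \ref{thm:recall}(iv), since $|X|$ has cohomological dimension at most $d$. By Lemma \ref{lem:global}, for $i\neq0$ the Banach space $H^i(Y,\sM_n(k))$ has zero dual. Being of countable type, it is zero. Proposition \ref{prop:serre}(i) finishes the proof.
\end{proof}

\egapar It follows that $\sM=(\sM_n)_n$ is a coadmissible $K$-equivariant $\sD$-module. We can now prove the Main Theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i): Put $A_n=\sA_n(U)$ and $P_n=R\Gamma(U,\sP_n)$. By Theorem \ref{thm:recall}(iv) and Proposition \ref{prop:key}(ii),
\begin{equation}\label{eq:local}
R\Gamma(\pi^{-1}U',\Ola)\simeq\colim_nP_n\Lo_{A_n}\big(\sO(U')\ho D_n'\big).
\end{equation}
Consider also the coinduced left $A_n$-modules
\[
J_n=\Hom^{\mathrm{cts}}_{\sO(U)}(A_n,\sO(U'))=\Hom^{\mathrm{cts}}_C(D_n,\sO(U')).
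\]
The maps $D_{n+1}\to D_n$ are compact, so both $(\sO(U')\ho D_n')_n$ and $(J_n)_n$ present the Ind-Banach space $C^{\mathrm{la}}(K,\sO(U'))$. Elements $g\in K$ and $f\in\sO(U)$ act on a function $\phi$ in the first system, and on a function $\psi$ in the second, by
\[
(g\phi)(h)=g\,\phi(hg),\quad(f\phi)(h)=f\,\phi(h),\qquad
(g\psi)(h)=\psi(hg),\quad(f\psi)(h)=h(f)\,\psi(h).
\]
The action of $K$ on $\sO(U')$ is locally analytic, so the formula $\psi(h)=h\,\phi(h)$ defines an isomorphism between the two systems. It intertwines the displayed actions, and hence, by density, the actions of the $A_n$. Since $P_n$ is compatible with base change in $n$, we may replace $\sO(U')\ho D_n'$ by $J_n$ in \eqref{eq:local}.

Let $P_n^*$ be the dual of $P_n$ over $A_n$, so that $\sM_n(U)=\omega(U)\otimes P_n^*$. Finite projective $A_n$-modules are projective Banach $\sO(U)$-modules. Hence
\[
P_n\Lo_{A_n}J_n\simeq R\Hom_{A_n}(P_n^*,J_n)\simeq R\Hom^{\mathrm{cts}}_{\sO(U)}(P_n^*,\sO(U'))\simeq R\Hom^{\mathrm{cts}}_{\sO(U)}(\sM_n(U),\omega(U')).
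\]
It remains to compare the actions. A section $v$ of $\Ola$ corresponds to the function $\phi(h)=h^{-1}v$. So the actions of $f\in\sO(U')$ and $g\in K$ on $\Ola$ are induced by the operators $\psi\mapsto f\cdot\psi(-)$ and $\psi\mapsto g\,\psi(g^{-1}-)$. These induce the usual actions on $R\Hom^{\mathrm{cts}}$.

(ii): Let $D^+$ be the natural $\sO_E$-form of the unit ball of $D_n$. Then $D^+/p^m$ is a union of finite representations of $K$. For a finite representation, Kummer-\'etale cohomology of $X$ agrees with Betti cohomology of $\mathrm{Sh}$, and tensoring with $\sO^+$ changes it by the extension of scalars to $\sO_C$, up to almost zero modules \cite[Theorems 4.6.1 and 6.2.1]{DLLZ}. Pass to the union, then to the limit over $m$, and invert $p$. We obtain an equivalence of complexes of right $D_n$-modules
\[
R\Gamma(X,\sE(D_n))\simeq\Hom_\Lambda(\tilde C_\bullet,D_n).
\]
Together with \eqref{eq:global} for $k=0$, this gives $R\Gamma(Y,\sM_n)\simeq D_n\otimes_\Lambda\tilde C_\bullet[-d]$. By flatness, $H^i(Y,\sM_n)=D_n\otimes_\Lambda\tilde H_{d-i}$. The limit of these modules is the dual of $\tilde H^{d-i,\mathrm{la}}$, by \cite[Theorem 7.1]{ST}.

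(iii): This follows from (ii) and Proposition \ref{prop:regular}.

(iv): Local projectivity is Proposition \ref{prop:projective}. It implies that $\sM_n(U)$ is a projective Banach $\sO(U)$-module. By (i), $H^i(\pi^{-1}U',\Ola)=0$ for $i>0$. Every rational subdomain $U'$ of a standard affinoid is stable under some open subgroup of $K$. We may replace $K$ by this subgroup, because here $\tilde X$ involves no choice of compactification. Hence $R^i\pi_*\Ola=0$ for $i>0$.

(v): This follows from (ii) and Theorem \ref{thm:hull}, since a finite projective module is its own double dual.
\end{proof}

\egapar\label{par:sen} We now describe the action of $Z$ on $N_n:=D_n\otimes_\Lambda\tilde H_d$, in the situation of Theorem \ref{thm:main}(iv). Part (i) gives a pairing of $\sM$ with $\pi_*\Ola$, with values in $\omega$, which is $\sO_Y$-bilinear and $K$-equivariant. By construction, the duality between $H^0(Y,\sM)$ and $\tilde H^{d,\mathrm{la}}$ is this pairing followed by the trace. Differentiating, we see that the pairing is equivariant for $\sO_Y\otimes\fg$. Locally $\theta$ is represented by a section of $\sO_Y\otimes\fg$, which acts on $\omega$ by a constant $a$. So the action of $\theta$ on $N_n$ is the transpose of the action of $a-\theta$ on $\tilde H^{d,\mathrm{la}}$. By \cite[\S7]{RCb}, $\theta$ acts on $\tilde H^{d,\mathrm{la}}$ as the arithmetic Sen operator, up to sign.

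The stabilizer of $\mu$ in the Weyl group of $G$ is the Weyl group of $M$. Hence $Z(\fg)[\theta]$ and $Z$ have the same field of fractions. Both $\sD_n(U)$ and $N_n\subseteq\bigoplus_w\sM_n(U_w)$ are torsion-free over $Z$. So the action of $Z$ on $N_n$ is determined by $K$ and the Sen operator, and Theorem \ref{thm:main}(v) takes the explicit form
\[
\sM_n(U)^*=\{\varphi\in\Hom_{D_n}(N_n,\sD_n(U)):\varphi\circ\theta=\theta\,\varphi\}.
\]

\section{Bonus: coherent cohomology and weight one}\label{sec:bonus}

\egapar The results of this section are not needed for the Main Theorem. They show that $\sM$ also computes classical coherent cohomology, and that the double dual in Theorem \ref{thm:main}(v) cannot be omitted. Let $\sV$ be the equivariant bundle on $Y$ attached to a representation of $M$. For $n\gg0$ the sheaf $\omega\otimes\sV$ is a coherent left $\sD_n$-module.

\begin{prop}\label{prop:coherent}
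For every Shimura variety as in Paragraph \ref{par:setup} and every $n\gg0$, there is a natural equivalence
\[
R\Hom_{\sD_n}(\sM_n,\omega\otimes\sV)\simeq R\Gamma(X,\sV^{\mathrm{can}}).
\]
In particular, \eqref{eq:intro} holds if $\mathrm{Sh}$ is compact or is a curve.
\end{prop}

\begin{proof}
By \eqref{eq:dualD} and the projection formula, the left side is the Kummer-\'etale cohomology of $\sN_n\Lo_{\bar\pi^{-1}\sD_n}\bar\pi^{-1}(\omega\otimes\sV)$. The action of $\sD_n$ on $\omega\otimes\sV$ defines a map from this complex to $\nu_*\sE(\sV)=\sV^{\mathrm{can}}$. We check that it is an equivalence over $X_U$, for $U$ standard.

Let $F^\bullet$ be a resolution of $\omega\otimes\sV$ over $U$ by finite free $\sD_n$-modules, with the augmentation included. We must show that $\sQ^\bullet=\nu_*\sE(\omega^{-1}\otimes F^\bullet)$ is exact. The complex $F^\bullet(U)$ is exact and bounded above, and its terms are projective Banach $\sO(U)$-modules. So it is split, and $\sE(\omega^{-1}\otimes F^\bullet)$ is exact. All terms of this last complex have zero Higgs field. By Theorem \ref{thm:recall}(ii) there is a spectral sequence
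\[
E_2^{i,j}=\mathcal{H}^i(\sQ^\bullet)\otimes\Omega^j_X(\log)\ \Longrightarrow\ 0.
\]
If $i$ were the largest integer with $\mathcal{H}^i(\sQ^\bullet)\neq0$, then $E_2^{i,d}$ would survive. Hence $\sQ^\bullet$ is exact. The last assertion follows from Theorem \ref{thm:main}(v).
\end{proof}

\begin{cor}\label{cor:weightone}
Let $X$ be a modular curve, so that $Y=\mathbf{P}^1$, and put $N_n=D_n\otimes_\Lambda\tilde H_1$. For $n\gg0$, the space of modular forms of weight one and level $K^pK$ is
\[
\Hom_{\sD_n}\big(\operatorname{coker}(\Loc N_n\to(\Loc N_n)^{**}),\ \sO_{\mathbf{P}^1}(-1)\big).
\]
If this space is non-zero, then neither of the two morphisms in Theorem \ref{thm:main}(iii) is an equivalence before localization.
\end{cor}

\begin{proof}
Let $\sV$ be the line bundle of degree one which corresponds to forms of weight one. Then $\omega\otimes\sV$ has degree $-1$; this is the module denoted by $\sO_{\mathbf{P}^1}(-1)$ in the statement. It has no cohomology. By adjunction it receives no non-zero map from any object in the image of $\Loc$ or of $\mathbf{L}\Loc$. Both assertions now follow from Proposition \ref{prop:coherent} and Theorem \ref{thm:main}(v).
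\end{proof}

\egapar Eisenstein series of weight one exist as soon as $K$ is small enough. So the restriction to regular infinitesimal characters in Theorem \ref{thm:main}(iii) is necessary already in the case considered by Pan.

\end{document}
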